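\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\M{\mathcal M}
\def\homeo{\textnormal{Homeo}}
\def\diff{\textnormal{Diff}}
\def\Hom{\textnormal{Hom}}
\def\fix{\textnormal{fix}}
\def\eps{\varepsilon}

\begin{document}

\title{Smoothable and nonsmoothable group actions on the interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston and Calegari gave necessary conditions for a group of homeomorphisms of the interval to be conjugate to a group of $C^1$ diffeomorphisms. We show that for countable groups acting without crossings on the interval or the circle, zero entropy is a necessary and sufficient condition. In particular, every action of a group of subexponential growth is conjugate to a $C^1$ action. When crossings are allowed, we show that there is no Borel criterion, either for actions or for abstract groups.
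\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}
Let $M$ be the interval $I=[0,1]$ or the circle $S^1=\R/\Z$. All actions on $M$ are by orientation-preserving homeomorphisms. An action is {\em smoothable} if it is topologically conjugate into $\diff^1_+(M)$. A {\em crossing} (or resilient pair) is a closed interval $D$ together with group elements $f,g$ such that $fD$ and $gD$ are disjoint and lie in the interior of $D$. An action has {\em zero entropy} if the number of disjoint translates of any interval grows subexponentially with word length (Definition~\ref{entropy}).

\begin{thmA}
For an action of a countable group $G$ on $M$, the following are equivalent.
\begin{enumerate}
\item The action has zero entropy.
\item The action is smoothable and has no crossing.
\item The action is conjugate to a $C^1$ action in which no element has a hyperbolic fixed point.
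\item For every finite $S\subset G$ and $\eps>0$, the action is conjugate to a $C^1$ action with $|\log s'|\le\eps$ for all $s\in S$.
\end{enumerate}
\end{thmA}

One would like to extend this to a criterion for all actions. Our second result shows that no Borel criterion exists, even for a fixed locally indicable group, namely Thompson's group $F$.

\begin{thmB}
The following sets are complete analytic, and in particular are not Borel:
\begin{enumerate}
\item the set of smoothable actions in $\Hom(F,\homeo_+(I))$;
\item the set of marked $4$-generator groups that embed in $\diff^1_+(I)$.
\end{enumerate}
The second statement remains true if one considers only locally indicable groups.
\end{thmB}

\subsection{Acknowledgment}
The implication $(2)\Rightarrow(1)$ in Theorem~A is due to Hurder \cite{Hurder}; we include a proof because we need a precise form of it. Changing coordinates by means of an almost invariant measure is an idea of Deroin, Kleptsyn and Navas \cite{DKN,Navas_conj}. Section~\ref{hyp} uses a Pliss-type argument, and extends to infinite orbits the M\"uller--Tsuboi flattening trick in the form used in \cite{Navas_conj}. Section~\ref{lengths} combines the construction of Ghys and Sergiescu \cite{GS} with slowly varying weights as in \cite{Patterson,KMST}.

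\section{Smoothable actions}

\subsection{Obstructions and constructions}
The basic obstruction to smoothing is the following.

\begin{theorem}[Thurston \cite{Thurston}]
Every nontrivial finitely generated subgroup of $\diff^1_+(I)$ surjects onto $\Z$. That is, $\diff^1_+(I)$ is locally indicable.
\end{theorem}

Calegari \cite{Calegari} extracted from the proof a stronger condition, which compares how far commutators and generators move points near a common fixed point. He used it to exhibit a nonsmoothable action of a free group. Navas \cite{Navas_LI} then found a finitely generated locally indicable group that does not embed in $\diff^1_+(I)$. Further obstructions come from hyperbolic fixed points \cite{CC,BMNR,BLT}.

In the other direction, every action of a countable group is conjugate to a bi-Lipschitz action \cite{DKN}. For groups of subexponential growth the Lipschitz constants can be taken close to $1$ \cite{Navas_conj}. Parkhe \cite{Parkhe} showed that actions of finitely generated virtually nilpotent groups are smoothable. The closest result to Theorem~A is due to Kim, Matte Bon, de la Salle and Triestino \cite{KMST}: an action whose orbits grow subexponentially is {\em semi}-conjugate to a $C^1$ action. They ask whether conjugacy can be achieved for groups of subexponential growth. Navas asks whether every $C^1$ action without crossings can be conjugated arbitrarily close to an action by rotations, in the Lipschitz or the $C^1$ sense (\cite{Navas_conj} and \cite[Question~24]{Navas_ICM}; see also \cite[Question~4]{BF}). Theorem~A answers both questions affirmatively.

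\subsection{Disjoint translates}
From now on $S$ denotes a finite symmetric subset of $G$ containing the identity.

\begin{definition}\label{entropy}
For a nondegenerate closed interval $J$, let $N_S(J,n)$ be the largest number of pairwise disjoint intervals among the $gJ$ with $g\in S^n$. The action has {\em zero entropy} if $\frac1n\log N_S(J,n)\to0$ for all $S$ and $J$.
\end{definition}

This restates the vanishing of the geometric entropy of \cite{GLW} for all finitely generated subgroups, but we use only the definition above. Like Calegari's condition, it concerns the order structure of orbits: for $J=[p,q]\subset I$, the number $N_S(J,n)$ is the length of the longest sequence $g_1,g_2,\dots$ in $S^n$ with $g_i(q)<g_{i+1}(p)$.

\begin{corollary}
Let $G$ be a countable group acting on $M$.
\begin{enumerate}
\item If all orbits of finitely generated subgroups grow subexponentially, the action is smoothable. This applies to every action of a group of subexponential growth.
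\item If the action is $C^1$ and has no crossing, then a sequence of its topological conjugates converges in the $C^1$ topology to an action by rotations (to the trivial action, if $M=I$).
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), note that $N_S(J,n)\le |S^nx|$ for any $x\in J$. For (2), apply Theorem~A(4) with $\eps\to0$ and $S$ exhausting $G$, and pass to a subsequence.
\end{proof}

\begin{example}
Let $a$ act freely on the interior of $I$, with fundamental domains $I_i=a^iI_0$. Identify the interior of each $I_i$ with $\R$, compatibly with $a$, and let $b$ act on $I_i$ as translation by $t_i$. The group $\langle a,b\rangle$ has no crossing. If the $t_i$ are bounded then $N_S(J,n)=O(n^2)$, so the action is smoothable. This includes the case of rationally independent $t_i$, where orbits grow exponentially. If $t_i=2^i$ the entropy is positive, and we recover the nonsmoothable action of a Baumslag--Solitar group from \cite{CC}.
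\end{example}

\subsection{Almost invariant measures}\label{measures}
In this subsection $G$ acts on $S^1$ with zero entropy, and measures carry the weak topology. A finite measure $\mu$ is {\em $(S,\delta)$-invariant} if $\mu(sE)\le e^\delta\mu(E)$ for all $s\in S$ and all Borel sets $E$. This condition is closed, and by symmetry of $S$ it implies $\mu(sE)\ge e^{-\delta}\mu(E)$.

\begin{lemma}\label{support}
For all $S$ and $\delta>0$ there is an $(S,\delta)$-invariant probability measure of full support.
\end{lemma}
\begin{proof}
Fix a closed interval $J$. We construct an $(S,3\delta)$-invariant finite measure that gives $J$ positive mass. Summing over countably many $J$ with suitable weights then proves the lemma, since $\delta$ is arbitrary.

Choose disjoint nondegenerate closed intervals $J_1,\dots,J_m\subset J$. For an interval $K$, let $P_n(K)$ be the largest number of disjoint intervals of the form $gJ_i$, $g\in S^n$, contained in $K$. Take a largest disjoint family of such intervals in the whole circle, and let $E_n$ consist of one point from each member. Then $|E_n|\le\sum_iN_S(J_i,n)$ is subexponential in $n$. At most two members of the family meet $K$ without lying in $K$. Hence $|E_n\cap K|\le P_n(K)+2$, and by maximality of the family $P_n(K)\le|E_n\cap K|+2$. Since $P_n(sK)\le P_{n+1}(K)$ for $s\in S$, we get
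$$|E_n\cap sK|\le|E_{n+1}\cap K|+4.$$
So the finite measure $\lambda_m(E)=\sum_{n\ge0}e^{-\delta n}|E_n\cap E|$ satisfies $\lambda_m(J)\ge m$ and
\begin{equation}\label{coarse}
\lambda_m(sK)\le e^\delta\lambda_m(K)+C
\end{equation}
for every interval $K$, where $C=4/(1-e^{-\delta})$.

Write $N_n=N_S(J,n)$ and $Y_n=\bigcup_{g\in S^n}gJ$. In a minimal cover of $Y_n$ by these translates, each interval meets only its two neighbors in the cyclic order. Such a cover therefore has at most $2N_n+1\le 3N_n$ members. Iterating \eqref{coarse} gives $\lambda_m(Y_n)\le C'N_ne^{\delta n}\lambda_m(J)$, with $C'$ depending only on $\delta$. Thus the measures
$$\mu_m(E)=\frac1{\lambda_m(J)}\sum_{n\ge0}e^{-2\delta n}\lambda_m(E\cap Y_n)$$
have total mass bounded independently of $m$, and $\mu_m(J)\ge1$.

For an interval $K$ we have $sK\cap Y_n\subset s(K\cap Y_{n+1})$, and $K\cap Y_{n+1}$ has at most $3N_{n+1}+1$ components. Applying \eqref{coarse} to each component gives
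$$\mu_m(sK)\le e^{3\delta}\mu_m(K)+\frac Cm\sum_{n\ge0}e^{-2\delta n}(3N_{n+1}+1).$$
Let $\mu$ be a limit point of the $\mu_m$ as $m\to\infty$. Then $\mu(J)\ge1$. Moreover $\mu(sK)\le e^{3\delta}\mu(K)$ for all intervals $K$ whose endpoints avoid a certain countable set, and hence for all Borel sets.
\end{proof}

Call a probability measure {\em good} if it has full support and no atoms. Fix a countable basis of open intervals. Let $U_k$ be the set of probability measures whose atoms all have mass less than $1/k$, and which give positive mass to the first $k$ intervals of the basis. Each $U_k$ is open, and $\bigcap U_k$ is the set of good measures. Suppose we can choose $\mu_k\in U_k$ inductively, with $\mu_{k+1}$ as close to $\mu_k$ as we like. Then, by taking nested closed balls in the $U_k$, we can make $\mu_k$ converge to a good measure. We use this observation twice.

\begin{lemma}\label{good}
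For all $S$ and $\delta>0$ there is a good $(S,\delta)$-invariant measure.
\end{lemma}
\begin{proof}
Let $\mu$ be an $(S,\delta')$-invariant probability measure and let $\eta>0$. We show that $\mu$ is a limit of $(S,\delta'+4\eta)$-invariant probability measures of full support whose largest atom tends to $0$. The lemma follows by starting from Lemma~\ref{support} with $\delta/2$, and iterating with values of $4\eta$ that sum to $\delta/2$.

Let $\nu$ be an $(S,\eta)$-invariant probability measure of full support. For $y\ne x$ let $(x,y]$ be the positively oriented arc, and for $0<r\le1$ put
$$k_r(x,y)=\frac1{r+\nu((x,y])},\qquad Z_r(x)=\int k_r(x,y)\,d\nu(y),$$
with $k_r(x,x)=0$. Let $P_{r,x}$ be the probability measure $k_r(x,\cdot)\nu/Z_r(x)$. The integral of $y\mapsto1/\nu((x,y])$ over any arc $(x,y_0]$ is at least $1$. As these arcs shrink to the empty set, the integral must be infinite. So $Z_r(x)\to\infty$ as $r\to0$, and it follows that $P_{r,x}$ converges to the Dirac mass at $x$. Every atom of $P_{r,x}$ has mass at most $1/Z_r(x)$, and $Z_r(x)\ge(1-\nu(\{x\}))/2$ is bounded away from $0$.

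By dominated convergence, $\mu_r=\int P_{r,x}\,d\mu(x)$ tends to $\mu$ and its largest atom tends to $0$. It has full support. Applying $s\in S$ changes each of $k_r$ and $\nu$ by a factor between $e^{-\eta}$ and $e^{\eta}$, so $P_{r,sx}(sE)\le e^{4\eta}P_{r,x}(E)$. Hence $\mu_r$ is $(S,\delta'+4\eta)$-invariant.
\end{proof}

The next lemma is what turns Lipschitz control into $C^1$ control.

\begin{lemma}\label{mollify}
Let $\mu$ be an $(S,\delta)$-invariant probability measure and $\nu$ a good $(S,\eta)$-invariant measure. Then $\mu$ is a limit of probability measures $u\nu$, where $u$ is continuous and positive, and
$$|\log u(sx)-\log u(x)|\le\delta+2\eta\qquad\text{for all } s\in S,\ x\in S^1.$$
\end{lemma}
\begin{proof}
Choose the coordinate on $S^1$ in which $\nu$ is Lebesgue measure, and let $d$ be the distance. Each $s\in S$ is $e^\eta$-bi-Lipschitz. Put
$$u_r(x)=a_r\int\frac{d\mu(y)}{(r+d(x,y))^2},$$
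where $a_r$ is the constant making $\int u_r\,d\nu=1$. This is convolution with an approximate identity, so $u_r\nu\to\mu$ as $r\to0$. To compute $u_r(sx)$, substitute $sy$ for $y$. The kernel changes by a factor of at most $e^{2\eta}$, whatever the value of $r$, and the measure by a factor of at most $e^\delta$.
\end{proof}

\begin{proposition}\label{smooth}
For all $S$ and $\eps>0$, the action is conjugate to a $C^1$ action without hyperbolic fixed points in which $|\log s'|\le\eps$ for $s\in S$.
\end{proposition}
\begin{proof}
Let $S=S_1\subset S_2\subset\cdots$ exhaust $G$, put $\delta_k=2^{-k}\eps/3$, and let $\nu_k$ be a good $(S_k,\delta_k)$-invariant measure. We construct positive continuous functions $f_k$ such that $\mu_k=f_k\nu_k$ is a probability measure, starting with $f_1=1$.

Given $f_k$, apply Lemma~\ref{mollify} with $S_k$ to approximate $\nu_k$ by $u_k\nu_{k+1}$, and let $f_{k+1}$ be $f_ku_k$ times a normalizing constant. Since $f_k$ is continuous, we can make $\mu_{k+1}$ as close to $\mu_k$ as we like. Each $\mu_k$ is good, so we can arrange that $\mu_k$ converges to a good measure $\mu$.

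Put $c_k(g,x)=\log f_k(gx)-\log f_k(x)$. For $g\in S_k$ we have
$$|c_{k+1}(g,x)-c_k(g,x)|\le\delta_k+2\delta_{k+1}.$$
So for each $g\in G$ the functions $c_k(g,\cdot)$ converge uniformly to a continuous function $c(g,\cdot)$. It vanishes at the fixed points of $g$, and $|c(s,\cdot)|\le\eps$ for $s\in S$. For $g\in S_k$ and continuous $v\ge0$,
$$e^{-\delta_k}\int v\,e^{c_k(g,\cdot)}d\mu_k\le\int v\circ g^{-1}\,d\mu_k\le e^{\delta_k}\int v\,e^{c_k(g,\cdot)}d\mu_k.$$
In the limit, $\mu(gE)=\int_Ee^{c(g,\cdot)}d\mu$ for all Borel sets $E$. In the coordinate in which $\mu$ is Lebesgue measure, $g$ is therefore $C^1$ with derivative $e^{c(g,\cdot)}$.
\end{proof}

\subsection{Hyperbolic fixed points}\label{hyp}
We turn to the converse. Write $B(x,r)$ for the closed ball. The following distortion estimate is standard.

\begin{lemma}\label{distortion}
Let $S$ be a finite set of $C^1$ diffeomorphisms of $M$, and let $\eps>0$. For all sufficiently small $r$ the following holds. If $s_i\in S$, $C\ge0$ and $\log(s_k\cdots s_1)'(x)\le C-2\eps k$ for all $k\le n$, then $\log(s_k\cdots s_1)'\le C-\eps k$ on $B(x,re^{-C})$ for all $k\le n$.
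\end{lemma}
\begin{proof}
Take $r$ so that each $\log s'$ varies by at most $\eps$ between points at distance at most $r$. By induction on $k$, the image of the ball stays within $r$ of the image of $x$, and the estimate follows.
\end{proof}

The {\em multiplier} of $g$ at a fixed point $p$ is $g'(p)$.

\begin{lemma}\label{flatten}
Let $G$ act on $S^1$ by $C^1$ diffeomorphisms, let $O$ be an orbit all of whose points are isolated in $O$, and let $0<\alpha<1$. There is a topologically conjugate $C^1$ action in which multipliers at points of $O$ are raised to the power $\alpha$, and all other multipliers are unchanged.
\end{lemma}
\begin{proof}
For $y\in O$ let $r_y=\frac13\min\{\frac12,d(y,O-\{y\})\}$. The balls $B(y,r_y)$ are disjoint, so $r_y\to0$ as $y\to\infty$, meaning as $y$ leaves every finite subset of $O$. Fix $g\in G$. It permutes $O$ and is uniformly differentiable, so $r_{gy}\le(g'(y)+o(1))r_y$. The same bound for $g^{-1}$ gives $r_{gy}/r_y=g'(y)+o(1)$. Hence the rescaled maps
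$$g_y(t)=\frac{g(y+r_yt)-g(y)}{r_{gy}},\qquad|t|\le1,$$
which fix $0$, converge to the identity in $C^1$ as $y\to\infty$.

Let $\psi_0$ be an odd increasing homeomorphism of $\R$ which is the identity for $|t|\ge1/2$, equals $t^\alpha$ for small $t>0$, and is a $C^1$ diffeomorphism away from $0$. Define $\psi(y+r_yt)=y+r_y\psi_0(t)$ on each ball, and let $\psi$ be the identity elsewhere. Put $\hat g=\psi g\psi^{-1}$. The set $O'$ of accumulation points of $O$ is closed, invariant, and disjoint from the balls. Off $O\cup O'$ the map $\psi$ is a local $C^1$ diffeomorphism, so multipliers there are unchanged, and
$$\hat g'(\psi x)=g'(x)R(x),\qquad R(x)=\psi'(gx)/\psi'(x).$$
For $x=y+r_yt$ close to $y\in O$ we have $R(x)=(g_y(t)/t)^{\alpha-1}$, which extends continuously to $t=0$. So $\hat g$ is $C^1$ near $y$, and $\hat g'(y)=g'(y)^\alpha$ if $gy=y$.

As $x$ approaches $O'$, the factor $R(x)$ is either $1$ or of the form $\psi_0'(g_y(t))/\psi_0'(t)$ with $y\to\infty$. This ratio tends to $1$ uniformly in $t$, because $g_y(t)/t\to1$ uniformly and $\log\psi_0'(t)$ is a uniformly continuous function of $\log|t|$. So the continuous function $\hat g-g$ vanishes on $O'$, is $C^1$ off $O'$, and has derivative tending to $0$ at $O'$. By the mean value theorem it is $C^1$ everywhere, with derivative $0$ on $O'$.
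\end{proof}

\begin{proposition}[compare Hurder \cite{Hurder}]\label{hurder}
Suppose $G$ acts on $M$ by $C^1$ diffeomorphisms, and every hyperbolic fixed point of every element is isolated in its $G$-orbit. Then the action has zero entropy.
\end{proposition}
\begin{proof}
By doubling the interval we may assume $M=S^1$. We may also assume that $S$ generates $G$. Fix $\eps>0$, and call $p$ {\em steep} if it is fixed by a word $w$ in $S$, of some length $n\ge1$, with $\log w'(p)\le-\eps n$.

Only finitely many orbits contain steep points. Indeed, after permuting $w=s_n\cdots s_1$ cyclically and moving $p$ along its orbit, we have $\log(s_k\cdots s_1)'(p)\le-\eps k$ for all $k\le n$. (Start the word where the partial sums of $\log s_i'+\eps$ are largest.) By Lemma~\ref{distortion}, $w$ is then a contraction of $B(p,r)$, where $r<1/4$ depends only on $S$ and $\eps$. Suppose that $p\ne q$ are two such points, with words $w,v$, and that $d(p,q)<r$. Then $v(p)$ lies strictly between $p$ and $q$, so the points $w^kv(p)$ accumulate on $p$, contrary to the hypothesis. Hence there are finitely many such points.

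Apply Lemma~\ref{flatten} to each of these orbits in turn, with $\alpha$ small. This does not change the numbers $N_S$, so we may assume there are no steep points. We claim that for some constant $C$,
\begin{equation}\label{lower}
\log g'(x)\ge-C-2\eps n\qquad\text{for all } g\in S^n,\ x\in S^1.
\end{equation}
Write $g=s_n\cdots s_1$, $x_k=s_k\cdots s_1(x)$ and $b_k=\log(s_k\cdots s_1)'(x)+2\eps k$. The increments of $b_k$ are bounded by a constant $L$. Suppose $b_n<-qL$ for a large integer $q$. For $0\le i\le q$ let $k_i$ be the last index with $b_{k_i}\ge-iL$. The $k_i$ are strictly increasing, and $b_k<b_{k_i}$ for all $k>k_i$. So Lemma~\ref{distortion} applies, with constant $0$ and a uniform radius $r$, to the part of the word that starts at $x_{k_i}$.

If $q$ is large enough in terms of $r$ and $\eps$, the pigeonhole principle gives $i<j$ with $d(x_{k_i},x_{k_j})<r/2$ and $e^{-\eps(j-i)}<1/2$. The subword from $k_i$ to $k_j$ then maps $B(x_{k_i},r)$ into itself and has a steep fixed point. This contradiction proves \eqref{lower}. It follows that $N_S(J,n)\le e^{C+2\eps n}/|J|$, and $\eps$ was arbitrary.
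\end{proof}

\begin{proof}[Proof of Theorem A]
Proposition~\ref{smooth} shows that (1) implies (3) and (4). If $M=I$, glue the endpoints to get an action on $S^1$ with zero entropy, and cut at the global fixed point after conjugating. A crossing gives $N_S(D,n)\ge2^n$ for suitable $S$, so (1) also implies (2).

In the coordinate given by (4) we have $N_S(J,n)\le e^{\eps n}/|J|$, so (4) implies (1). By Proposition~\ref{hurder}, (3) implies (1). Finally, suppose a hyperbolic fixed point $p$ of a $C^1$ action is not isolated in its orbit. Choose $w$ contracting a closed interval $D$ about $p$ to $p$, and $g$ with $g(p)\ne p$ in the interior of $D$. Then $w^n$ and $gw^n$ form a crossing for large $n$. So (2) implies (1), again by Proposition~\ref{hurder}.
\end{proof}

\begin{remark}
The regularity in Theorem~A cannot be raised to $C^{1+\alpha}$ for any $\alpha>0$, since groups of intermediate growth can act faithfully on $I$ but do not embed in $\diff^{1+\alpha}_+(I)$ \cite{Navas_growth}.
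\end{remark}

\section{Nonsmoothable actions}

\subsection{Blowing up an orbit of Thompson's group}
Thompson's group $F$ consists of the piecewise linear homeomorphisms of $I$ with dyadic breakpoints and slopes powers of $2$. It has two generators. Let $\varphi(x)=2x \bmod 1$. Each $f\in F$ satisfies an identity $\varphi^a\circ f=\varphi^b$, with $a,b\ge0$, on each interval of some dyadic partition.

Fix an irrational $z\in I$, and let $X$ be the set of $x$ with $\varphi^m(x)=\varphi^k(z)$ for some $m,k\ge0$. A finite order-preserving collection of affine maps between disjoint standard dyadic intervals in $(0,1)$, with distinct endpoints, extends to an element of $F$. It follows that $X$ is the $F$-orbit of $z$, and that $F$ is transitive on increasing pairs in $X$. The stabilizer $F_z$ consists of the elements that are the identity near $z$.

\begin{definition}
The action $\rho_z$ of $F$ on $I$ is obtained by replacing each $x\in X$ with an interval $J_x$, where $\rho_z(f)J_x=J_{fx}$ and $F_z$ acts trivially on $J_z$. It is well defined up to conjugacy. With $H=\langle a,b\mid aba^{-1}=b^2\rangle$, let
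$$G_z=\Big(\bigoplus_{x\in X}H_x\Big)\rtimes F,$$
where $F$ permutes the copies $H_x$ of $H$.
\end{definition}

The group $G_z$ has four generators, two from $F$ and two from $H_z$. It is locally indicable, because $F$ and $H$ are, and this property passes to direct sums and extensions.

Let $\M$ be the Choquet simplex of $\varphi$-invariant probability measures on the circle. The measure-theoretic entropy $h:\M\to[0,\log2]$ is affine and upper semicontinuous \cite{Walters}. A convex set $L\subset\M$ is a {\em face} if it contains $\nu$ whenever it contains $t\nu+(1-t)\nu'$ with $\nu,\nu'\in\M$ and $0<t<1$. Let $V(z)\subset\M$ be the set of limit points of the empirical measures $\frac1n\sum_{i<n}\delta_{\varphi^iz}$, and let $L(z)$ be the smallest closed face containing $V(z)$.

Finally, let $\Lambda\subset[\frac17,\frac37]\cup[\frac47,\frac67]$ be the set of points whose binary expansion has no three consecutive equal digits. This is a mixing subshift of finite type with positive entropy.

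\begin{theorem}\label{blowup}
For irrational $z\in\Lambda$ the following are equivalent.
\begin{enumerate}
\item The group $G_z$ embeds in $\diff^1_+(I)$.
\item The action $\rho_z$ is smoothable.
\item The entropy $h$ vanishes on $L(z)$.
\end{enumerate}
\end{theorem}

We prove this in the next two subsections.

\subsection{Lyapunov exponents}
Say that $z$ {\em wanders} if there are a $C^1$ action of $F$ on $I$ and pairwise disjoint nonempty open intervals $W_x$, $x\in X$, with $fW_x=W_{fx}$. This certainly holds if $\rho_z$ is smoothable.

\begin{lemma}\label{lamps}
If $G_z$ embeds in $\diff^1_+(I)$, then $z$ wanders.
\end{lemma}
\begin{proof}
Since $b\in H_z$ acts nontrivially, some interval has pairwise disjoint images under the powers of $b$. For $0\le k<2^n$ the element $b^k$ has length at most $3n$ in $a$ and $b$. So the action of $H_z$ does not have zero entropy. By Proposition~\ref{hurder}, some $g\in H_z$ has a hyperbolic fixed point $p_z\notin\fix(H_z)$. Let $W_z$ be the component of $I-\fix(H_z)$ containing $p_z$.

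We use the familiar fact that the centralizer of $g$ in $\diff^1_+(I)$ fixes $p_z$. Indeed, the fixed points of $g$ with multiplier $g'(p_z)$ form a closed discrete set, hence a finite one, and the centralizer permutes this set preserving order. So $F_z$, and $H_y$ for $y\ne z$, fix $p_z$ and preserve $W_z$. We may therefore define $p_{fz}=f(p_z)$ and $W_{fz}=fW_z$ for $f\in F$.

Let $x\ne y$. The group $H_y$ preserves $W_x$, so it fixes the endpoints of $W_x$, and these do not lie in $W_y$. Hence if $W_x$ meets $W_y$, then $W_y\subset W_x$, and by symmetry $W_x=W_y$. This is impossible, since $H_y$ fixes $p_x\in W_x$ and fixes no point of $W_y$.
\end{proof}

\begin{lemma}\label{face}
If $z\in\Lambda$ wanders, then $h$ vanishes on $L(z)$.
\end{lemma}
\begin{proof}
Since $F$ is transitive on increasing pairs, the $W_x$ are arranged in the order of $X$ or in the reverse order. After a reflection, assume the former. Define
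$$\pi(\xi)=\sup\{x\in X: W_x\text{ meets }[0,\xi]\},\qquad\sup\emptyset=0.$$
This map is nondecreasing, intertwines the $C^1$ action with the standard one, and sends $W_x$ to $x$. Its image is dense in $I$, so it is continuous and onto.

There are elements $g_0,g_1\in F$ that agree with $\varphi$ on $(\frac18,\frac7{16})$ and $(\frac9{16},\frac78)$ respectively. Let $\Psi$ be given by the $C^1$ action of $g_0$ and $g_1$ on the $\pi$-preimages of these two intervals. Then $\Psi$ is a local $C^1$ diffeomorphism defined near $\pi^{-1}(\Lambda)$, and $\pi\Psi=\varphi\pi$. Let $K$ be the set of points of $\pi^{-1}(\Lambda)$ near which $\pi$ is not constant. It is compact and $\Psi(K)\subset K$. For a $\Psi$-invariant probability measure $m$ on $K$ put $\chi(m)=\int\log\Psi'\,dm$.

We claim that $\chi\ge0$. Otherwise $\chi(m)<-2\eps<0$ for some ergodic $m$, and the ergodic theorem gives $\xi\in K$ and $C\geq 0$ with $\log(\Psi^n)'(\xi)\le C-2\eps n$ for all $n$. By Lemma~\ref{distortion}, all iterates of $\Psi$ are defined on a small interval $U$ about $\xi$. But $\pi(U)$ is nondegenerate and $\pi(\Psi^nU)$ has length $2^n|\pi(U)|$, which is absurd.

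Let $Z=\{m:\chi(m)=0\}$ and $L=\pi_*Z$. Both sets are compact and convex. Ruelle's inequality \cite{Ruelle} says that an ergodic measure of a $C^1$ map in dimension one has entropy at most $\max(\chi,0)$. We apply it to a $C^1$ extension of $\Psi$ from a neighborhood of $K$. By ergodic decomposition the measures in $Z$ have zero entropy, and so do their factors in $L$.

The set $L$ is a face of $\M$. For suppose $m\in Z$ and $\pi_*m=t\nu+(1-t)\nu'$. Then $\nu=u\cdot\pi_*m$ for an invariant function $0\le u\le1/t$. The lift $m'=(u\circ\pi)m$ of $\nu$ is invariant and satisfies $tm'\le m$. Since $\chi\ge0$, we get $m'\in Z$, so $\nu\in L$.

It remains to show that $V(z)\subset L$. The intervals $A_n=\pi^{-1}(\varphi^nz)$ are nondegenerate and disjoint, so $|A_n|\to0$, and $\Psi(A_n)=A_{n+1}$. Let $\xi\in K$ be an endpoint of $A_0$. By uniform continuity of $\log\Psi'$ on $\pi^{-1}(\Lambda)$,
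$$\log(\Psi^n)'(\xi)=\log(|A_n|/|A_0|)+o(n)\le o(n).$$
So every limit point of the empirical measures of $\xi$ lies in $Z$. Every element of $V(z)$ is the projection of such a limit point.
\end{proof}

\subsection{Choosing lengths}\label{lengths}
For a function $c$ on the circle write $c_n=\sum_{i<n}c\circ\varphi^i$.

\begin{lemma}\label{potential}
If $h$ vanishes on $L(z)$, there is a continuous function $c$ on the circle with $c(0)=0$ and $c_n(z)=o(n)$, such that
$$\sup_x\sum_{y\in\varphi^{-n}(x)}e^{-c_n(y)}\le e^{o(n)}.$$
\end{lemma}
\begin{proof}
The convex hull $L$ of $L(z)$ and the ergodic measure $\delta_0$ is a closed face on which $h$ vanishes. The function equal to $0$ on $L$ and to $\log2$ elsewhere is therefore concave, lower semicontinuous, and at least $h$. Edwards' separation theorem \cite[Theorem~II.3.10]{Alfsen} says that on a Choquet simplex, if a convex upper semicontinuous function lies below a concave lower semicontinuous one, then a continuous affine function lies between them. So there is a continuous affine $A\ge h$ on $\M$ that vanishes on $L$.

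Such a function has the form $A(\mu)=\int c\,d\mu$ with $c$ continuous \cite{IP}; we recall why. By the Hahn--Banach theorem, functions of this form are uniformly dense among continuous affine functions. So $A(\mu)=\sum_{k\ge0}\int u_k\,d\mu$, where $|\int u_k\,d\mu|\le2^{-k}$ on $\M$ for $k\ge1$. Replacing $u_k$ by a long Birkhoff average does not change these integrals and makes $\|u_k\|_\infty\le2^{1-k}$. Take $c=\sum u_k$.

Since $\delta_0\in L$ and $V(z)\subset L$, we have $c(0)=0$ and $c_n(z)=o(n)$. By the variational principle \cite[Theorem~9.10]{Walters}, the pressure of $-c$ is $\sup_\mu(h(\mu)-\int c\,d\mu)\le0$. The sets $\varphi^{-n}(x)$ are $(n,\frac14)$-separated, so this gives the last estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{blowup}]
Lemmas~\ref{lamps} and~\ref{face} show that each of (1) and (2) implies (3). Assume (3), and take $c$ from Lemma~\ref{potential}.

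Join each $x\in X$ to $\varphi(x)$ by an edge. Since $z$ is irrational, this makes $X$ a trivalent tree. Let $|x|$ be the distance from $x$ to $z$. Define $\ell_0$ on $X$ by $\ell_0(z)=1$ and $\ell_0(\varphi x)=e^{c(x)}\ell_0(x)$. If $|x|=n$, then $\varphi^m(x)=\varphi^k(z)$ with $m+k=n$, and $\ell_0(x)=e^{c_k(z)-c_m(x)}$. By Lemma~\ref{potential},
$$a_n=\sum_{|x|=n}\ell_0(x)\le e^{o(n)}.$$
Let $u(n)$ be the least concave majorant of $\log(1+n^2a_n)$. It is nonnegative and $o(n)$, so $u(n+1)-u(n)\to0$. The function $\ell_0(x)e^{-u(|x|)}$ is summable on $X$; let $\ell$ be its multiple with sum $1$. Then
$$\log\frac{\ell(\varphi x)}{\ell(x)}-c(x)\to0\qquad\text{as }|x|\to\infty.$$

Arrange closed intervals $J_x$ of length $\ell(x)$ in $I$ in the order of $X$, and let $\pi:I\to I$ be the continuous monotone map collapsing $J_x$ to $x$. Choose $C^1$ diffeomorphisms $\Phi_x:J_x\to J_{\varphi x}$ with derivative $e^{c(x)}$ at both endpoints, such that $\sup|\log\Phi_x'-c(x)|\to0$ as $|x|\to\infty$. For $f\in F$, define $\rho(f):J_x\to J_{fx}$ by composing these maps and their inverses along the path from $x$ to $fx$. Since $X$ is a tree, this is an action, and $F_z$ acts trivially on $J_z$. It extends to an action on $I$ by homeomorphisms, which represents $\rho_z$.

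We check that $\rho(f)$ is $C^1$. On a closed interval where $\varphi^a\circ f=\varphi^b$, set $\gamma(y)=c_b(y)-c_a(fy)$. At a dyadic point $y$ this equals
$$\sum_{i\ge0}c(\varphi^iy)-\sum_{i\ge0}c(\varphi^ify),$$
where the sums are finite because $c(0)=0$. So the definitions on adjacent intervals agree, and $\gamma$ is continuous on $I$. The distance from $x$ to $fx$ in the tree is bounded. Hence $\log\rho(f)'$ equals $\gamma(x)$ at the endpoints of $J_x$, and $\sup_{J_x}|\log\rho(f)'-\gamma(x)|\to0$ as $|x|\to\infty$. The function equal to $\rho(f)'$ on $\bigcup J_x$ and to $e^{\gamma\circ\pi}$ elsewhere is thus continuous and positive. Since $\bigcup J_x$ is invariant and has full measure, $\rho(f)$ is the integral of this function. This proves (2).

Finally, $H$ acts faithfully on $\R$ by $t\mapsto2t$ and $t\mapsto t+1$. Compactify $\R$ using the coordinate $1/\log|t|$ near each end. Both generators become $C^1$ with derivative $1$ at the endpoints. Let $H_z$ act on $J_z$ in this way, and trivially elsewhere. This action commutes with $\rho(F_z)$, and its conjugates by different cosets of $F_z$ have disjoint supports. Together with $\rho$ it gives a faithful $C^1$ action of $G_z$, proving (1).
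\end{proof}

\begin{example}
If the binary expansion of $z$ is the Fibonacci word $0100101001001\cdots$, then $L(z)$ is a single ergodic measure of zero entropy, and $G_z$ embeds in $\diff^1_+(I)$. If $z\in\Lambda$ is generic for a measure of positive entropy, then $G_z$ is a finitely generated locally indicable group with no faithful $C^1$ action on $I$.
\end{example}

\subsection{Trees}
To pass from $V(z)$ to $L(z)$ one must alternately take closures and generate faces, in general transfinitely often. This is the source of Theorem~B.

Let $\N^{<\N}$ be the set of finite sequences of natural numbers. Write $\emptyset$ for the empty sequence and $tk$ for $t$ followed by $k$. A {\em tree} is now a nonempty subset of $\N^{<\N}$ closed under initial segments. In the compact space of trees, those with an infinite branch form a complete analytic set \cite[Theorem~27.1]{Kechris}. That is, this set is analytic, and every analytic subset of $\N^\N$ is its preimage under a continuous map.

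\begin{lemma}\label{trees}
There is a continuous map $T\mapsto z_T$ from trees to irrational points of $\Lambda$ such that $h$ vanishes on $L(z_T)$ if and only if $T$ has an infinite branch.
\end{lemma}
\begin{proof}
We first construct measures $\nu_t$ on $\Lambda$, for $t\in\N^{<\N}$, that do not depend on $T$. Fix a metric on $\M$, and numbers $\eps_t\in(0,1)$ with $\sum_t\eps_t<\infty$. Let $\theta$ be the invariant measure on $\{\frac13,\frac23\}$, and let $\nu_\emptyset$ be an invariant measure on $\Lambda$ with positive entropy. Measures on periodic orbits are dense among the invariant measures of a mixing subshift of finite type \cite{Sigmund}. So, inductively, we can let $\nu_{tk}$ be a measure on a periodic orbit in $\Lambda$ within distance $\eps_{tk}$ of
$$m_t=(1-\eps_t)\theta+\eps_t\nu_t.$$
For $t\ne\emptyset$, let $w_t$ be a period of the binary expansion of this orbit, rotated so as to begin with $0$ and end with $1$.

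Given $T$, let $A$ be the set of $t$ for which no sequence $t'\in T$ of the same length satisfies $t'\le t$ in every coordinate. Note that $\emptyset\notin A$. Let $t_1,t_2,\dots$ list every nonempty sequence infinitely often. Put $v_j=w_{t_j}$ if $t_j\in A$, and $v_j=01$ otherwise. Define $z_T$ by the binary expansion
$$z_T=0.u_1u_2u_3\cdots,\qquad u_j=(01)^j\,0011\,v_j^{\,n_j}.$$
Here the $n_j$ are chosen independently of $T$, with $n_j/j$ larger than the greatest possible combined length of $u_1\cdots u_{j-1}$, $(01)^j0011$ and $v_{j+1}$.

The point $z_T$ lies in $\Lambda$, and its expansion is not eventually periodic. Each digit depends on only finitely many conditions on $T$, so the map is continuous. Stopping at the end of $u_j$ shows that $\nu_t\in V(z_T)$ for all $t\in A$. An initial segment ending within $u_{j+1}$ consists, apart from a vanishing proportion of its digits, of $O(j)$ runs of complete repetitions of the words $01$ and $v_i$. So $V(z_T)$ lies in the closed convex hull of $\theta$ and the $\nu_t$ with $t\in A$.

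Suppose $h$ vanishes on $L=L(z_T)$. Then $\nu_\emptyset\notin L$. If $\nu_t\notin L$, then $m_t\notin L$ because $L$ is a face, and so $\nu_{tk}\notin L$ for large $k$ because $L$ is closed. Hence there is $\beta\in\N^\N$ with $\nu_t\notin L$ for every initial segment $t$ of $\beta$. None of these segments is in $A$. So the elements of $T$ that are coordinatewise at most $\beta$ form an infinite, finitely branching tree. By K\"onig's lemma, $T$ has an infinite branch.

Conversely, suppose $T$ has an infinite branch $\alpha$. Let $Q$ be the set of $t$ that are smaller than $\alpha$ in at least one coordinate. Then $A\subset Q$ and $\emptyset\notin Q$. Let $E=\{\theta\}\cup\{\nu_t:t\in Q\}$, a countable set of measures on periodic orbits.

Consider a convergent sequence of measures $\nu_{tk}$ with distinct indices $tk\in Q$. After passing to a subsequence, either the $t$ are distinct or $t$ is constant. In the first case $\eps_t\to0$ and the limit is $\theta$. In the second case $k\to\infty$, which forces $t\in Q$, and the limit is $m_t$. So the closure $\overline E$ is countable and lies in the convex hull of $E$.

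Every point of the closed convex hull $L$ of $E$ is the barycenter of a probability measure on $\overline E$, and so is a countable convex combination of elements of $E$. Thus $L$ is exactly the set of invariant measures carried by a certain countable union of periodic orbits. It is therefore a closed face on which $h$ vanishes. It contains $V(z_T)$, and hence $L(z_T)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Both sets are analytic. The first is a projection of the closed set of triples consisting of an action, a $C^1$ action, and a conjugacy between them. The second is a projection of the Borel set of pairs consisting of a marked group and four $C^1$ diffeomorphisms satisfying exactly its relations. By Theorem~\ref{blowup} and Lemma~\ref{trees}, it remains to see that $G_z$ and $\rho_z$ depend continuously on the irrational $z$.

For $f,f'\in F$, each of the conditions $fz=f'z$ and $fz<f'z$ is locally constant in the irrational $z$. Whether a given word in the four generators is trivial in $G_z$ depends on finitely many conditions of the first kind. So $z\mapsto G_z$ is continuous in the space of marked groups, and its values are locally indicable.

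For $\rho_z$, enumerate $F$ as $f_1,f_2,\dots$, give $J_x$ the length $\sum_{f_iz=x}2^{-i}$, and let $F$ act by affine maps between these intervals. The endpoints of each $J_{f_iz}$ depend continuously on $z$. These intervals are dense in $I$, so by monotonicity $\rho_z(f)$ depends continuously on $z$ in the uniform topology.
\end{proof}

\begin{remark}
By Theorem~B and Souslin's theorem, the nonsmoothable actions do not form an analytic set. An obstruction that is witnessed by a point, a sequence or a measure satisfying some Borel condition defines an analytic set of actions. The obstructions of Thurston and Calegari are of this kind, as is positive entropy without crossings. So no countable list of such obstructions detects all nonsmoothable actions. The same is true for the finitely generated groups that fail to embed in $\diff^1_+(I)$.
\end{remark}

\end{document}
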